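\documentclass[english]{article}

\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{babel}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}

\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\re}{Re}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\R}{\mathbb{R}}

\title{Nearly logarithmic diameter in simple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
If a finitely generated dense subgroup of a compact simple Lie group is normalized by a rotation of even order greater than two, then every element is within $\delta$ of a word of length $(\log\frac1\delta)^{1+o(1)}$, and such a word can be found in time polynomial in $\log\frac1\delta$. No arithmetic condition is needed. In particular, the Solovay--Kitaev theorem holds with the optimal exponent for every universal gate set containing the phase gate.
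\end{abstract}

\section{Introduction}

This paper is about the rate at which a dense subgroup $\Gamma$ fills a connected compact simple Lie group $G$. Let $S$ be a finite symmetric generating set of $\Gamma$ and $\ell$ the word length. Give $G$ a bi-invariant Riemannian metric, write $|g|=d(g,1)$, and put
$$D(t)=\min\{n \,|\, \text{every $g\in G$ is within $e^{-t}$ of some $\gamma\in\Gamma$ with $\ell(\gamma)\leq n$}\}.$$
Counting words shows that $D(t)\gg t$. We say that $\Gamma$ has \emph{nearly logarithmic diameter} if, for some $C$ and all large $t$,
$$D(t)\leq t\,e^{C\sqrt{\log t}}.$$
We say that $\Gamma$ has \emph{short small elements} if, for some $C$ and all large $s$, there is $u\in\Gamma$ with
\begin{equation}\label{short}
\ell(u)\leq s\,e^{C\sqrt{\log s}}\qquad\text{and}\qquad s^{-C}e^{-s}\leq|u|\leq s^{C}e^{-s}.
\end{equation}
The lower bound on $|u|$ is the difficult part of \eqref{short}, since the pigeonhole principle gives no control on how small its elements are. Following the scheme of Kuperberg \cite{Ku}, we first prove a criterion.

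\begin{theorem}\label{criterion}
A finitely generated dense subgroup of a connected compact simple Lie group has nearly logarithmic diameter if and only if it has short small elements.
\end{theorem}

A spectral gap for the uniform measure on $S$ implies $D(t)\ll t$, as Harrow, Recht and Chuang observed \cite{HRC}. Bourgain and Gamburd \cite{BG1,BG2} for $SU(d)$, and Benoist and de Saxcé \cite{BS} in general, proved the gap for generators with algebraic entries, and it is conjectured to hold for all dense subgroups. These results give no efficient way of finding the words. Efficient algorithms of optimal order are known for certain arithmetic groups \cite{RS,PS}. For arbitrary generators one has the Solovay--Kitaev theorem, $D(t)\ll t^{3+\epsilon}$ \cite{KSV}. Using words of Elkasapy \cite{El}, Kuperberg \cite{Ku} lowered its exponent to $1.4404\ldots+\epsilon$, again with a polynomial time algorithm.

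We reach the exponent $1$ by replacing the arithmetic assumption with a symmetry. Call $a\in G$ a \emph{rotation} if $\Ad a=\exp(\theta\ad H)$ for some $\theta\in\R$ and some $H$ in the Lie algebra $\g$ such that the eigenvalues of $\ad H$ are $0,i,-i$. Its \emph{order} is that of $e^{i\theta}$. Every element of $SO(3)$ is a rotation. A unitary matrix with exactly two eigenvalues defines a rotation in $PU(d)$, whose order is that of their ratio. Rotations exist in all types except $G_2$, $F_4$ and $E_8$.

\begin{theorem}\label{main}
Let $G$ be a connected compact simple Lie group and $\Gamma$ a finitely generated dense subgroup. Assume that $\Gamma$ contains, or is merely normalized by, a rotation of even order greater than $2$. Then $\Gamma$ has nearly logarithmic diameter. Moreover, given $g\in G$ and $t$, a word of length $te^{O(\sqrt{\log t})}$ within $e^{-t}$ of $g$ can be computed in time polynomial in $t$.
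\end{theorem}

For example, the rotations of $\R^3$ by the same angle about two perpendicular axes generate a group normalized by the quarter-turn about the third axis. The theorem applies for every angle, algebraic or not, for which this group is dense. The main application is to quantum circuits, where the phase gate is a rotation of order $4$.

\begin{corollary}\label{gates}
Let $S\subset U(2^n)$ be a finite symmetric set generating a dense subgroup of $PU(2^n)$ that contains the phase gate $\diag(1,i)\otimes I$. Every unitary can be approximated within $\delta$, up to a scalar, by a product of
$$\log\tfrac1\delta\cdot\exp\Big(O\big(\sqrt{\log\log\tfrac1\delta}\,\big)\Big)$$
elements of $S$, which can be found in time polynomial in $\log\frac1\delta$.
\end{corollary}

This covers the Clifford group together with any gate outside it, such a set being universal by \cite{NRS}. The spectral gap conjecture itself is not settled here, and neither is the bound $D(t)\ll t$. Nothing is claimed for groups without the symmetry.

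\paragraph{}
Section~\ref{sec:criterion} contains the proof of Theorem~\ref{criterion}, and Section~\ref{sec:rotations} that of Theorem~\ref{main}.

\paragraph{}
Simplicity of $G$ means simplicity of $\g$. The following conventions are used throughout.
\begin{itemize}
\item[-] The constants in $O(\cdot)$, $\ll$ and $\simeq$ may depend on $G$, on $S$ and on the rotation. Commutators are $[g,h]=ghg^{-1}h^{-1}$, and they satisfy $|[g,h]|\ll|g||h|$.
\item[-] In algorithmic statements, $G$ is a fixed matrix group and $S$ is fixed. We assume that $p$ digits of the entries of the generators and of the target are available in time polynomial in $p$. Finitely many words and constants depending on $S$ are built into the algorithm.
\end{itemize}

\section{The diameter at small scales}\label{sec:criterion}

In this section $\Gamma$ is any finitely generated dense subgroup of $G$. One implication of Theorem~\ref{criterion} is immediate.

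\begin{proof}[Nearly logarithmic diameter $\Longrightarrow$ Short small elements]
Take $g$ with $|g|=e^{-s}$, and let $u$ be a word of length at most $D(s+1)$ within $e^{-s-1}$ of $g$.
\end{proof}

For the converse, an approximation is improved by multiplying it with conjugates of a small element $u$ of about the size of the error. The conjugators are needed only to low accuracy, so they can be found recursively. This is the idea of \cite{Ku}. We start by fixing finitely many auxiliary words.

\begin{lemma}\label{span}
There are $h_1,\dots,h_m\in\Gamma$ such that, for every nonzero $X\in\g$,
$$\sum_{j=1}^m\Ad(h_j)[\g,X]=\g.$$
\end{lemma}
\begin{proof}
For $X\neq0$, the subspaces $\Ad(h)[\g,X]$, $h\in G$, span a nonzero ideal, which must be $\g$. Finitely many of them already span, and they continue to do so when $X$ is perturbed. As the unit sphere of $\g$ is compact, a single tuple $(h_1,\dots,h_m)\in G^m$ works for all $X$. By compactness again, the set of such tuples is open, so it meets $\Gamma^m$.
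\end{proof}

The first use of these elements is to multiply sizes.

\begin{lemma}\label{multiply}
If $u,v\in G$ are close enough to the identity, there is $j$ such that
$$|[u,h_jvh_j^{-1}]|\simeq|u||v|.$$
\end{lemma}
\begin{proof}
Let $X,Y\in\g$ with $Y\neq 0$. If $X$ commutes with every $\Ad(h_j)Y$, invariance of the inner product shows that $X$ is orthogonal to every $\Ad(h_j)[\g,Y]$, so $X=0$. By compactness and homogeneity,
$$\max_j\big\|[X,\Ad(h_j)Y]\big\|\simeq\|X\|\|Y\|.$$
Near the origin, the smooth map $(X,Y)\mapsto\log[e^X,e^Y]$ vanishes when $X=0$ or $Y=0$, and its quadratic term is $[X,Y]$. Hence
$$\log[e^X,e^Y]=[X,Y]+O\big(\|X\|\|Y\|(\|X\|+\|Y\|)\big),$$
and the lemma follows.
\end{proof}

The second use is to correct errors. For $u,g_1,\dots,g_m\in G$, let
$$\Pi_u(g_1,\dots,g_m)=\prod_{j=1}^m h_j[g_j,u]h_j^{-1}.$$

\begin{lemma}[Correction]\label{correct}
There is $c>0$ with the following property. If $0<|u|\leq c$ and $|z|\leq c|u|$, then $z=\Pi_u(g_1,\dots,g_m)$ for some $g_j\in G$. Moreover, for all $g_j,g_j'\in G$,
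\begin{equation}\label{lip}
d\big(\Pi_u(g_1,\dots,g_m),\Pi_u(g'_1,\dots,g'_m)\big)\ll|u|\max_jd(g_j,g_j').
\end{equation}
\end{lemma}
\begin{proof}
Inequality \eqref{lip} follows from bi-invariance and from
$$d([g,u],[g',u])=|[g^{-1}g',u]|\ll|u|\,d(g,g').$$
Write $u=e^{rX}$ with $\|X\|=1$ and $r=|u|$. For $A=(A_j)\in\g^m$, set
$$F_{r,X}(A)=\frac1r\log\Pi_{e^{rX}}(e^{A_1},\dots,e^{A_m}).$$
The logarithm vanishes at $r=0$, so $F_{r,X}(A)$ is smooth in $(r,X,A)$ up to $r=0$. We have $F_{r,X}(0)=0$, and the differential of $F_{0,X}$ at the origin is
$$A\mapsto\sum_j\Ad(h_j)[A_j,X].$$
By Lemma~\ref{span} this map is onto. Let $L_X$ be its right inverse of least norm, which depends continuously on $X$.

By compactness there is $\rho>0$ such that, for all $r\leq\rho$ and all unit vectors $X$, the differential of $Y\mapsto F_{r,X}(L_XY)$ is within $\frac12$ of the identity on the ball $\|Y\|\leq\rho$. If $\|Z\|\leq\rho/2$, the map
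\begin{equation}\label{newton}
Y\mapsto Y-F_{r,X}(L_XY)+Z
\end{equation}
is then a $\frac12$-contraction of that ball. Its fixed point satisfies $F_{r,X}(L_XY)=Z$. Take $Z=r^{-1}\log z$ and $c=\rho/2$.
\end{proof}

We can now complete the proof of the criterion.

\begin{proof}[Short small elements $\Longrightarrow$ Nearly logarithmic diameter]
Let $C$ be as in \eqref{short} and let $t$ be large. Put
$$\lambda=\sqrt{\log t},\qquad M=\lceil e^{\lambda}\rceil,\qquad w=t/M.$$
Then $w$ is large and $w\geq(2C+2)\log t$. We claim that, for $w\leq s\leq t$,
\begin{equation}\label{step}
D(s+w)\leq D(s)+2mD(2w)+O(te^{C\lambda}).
\end{equation}

Given $g\in G$, choose $\gamma\in\Gamma$ with $\ell(\gamma)\leq D(s)$ such that $z=g\gamma^{-1}$ satisfies $|z|\leq e^{-s}$. Applying \eqref{short} with $s-(C+1)\log s$ in place of $s$, we get $u\in\Gamma$ with
$$\ell(u)\leq te^{C\lambda}\qquad\text{and}\qquad se^{-s}\leq|u|\leq s^{2C+1}e^{-s}.$$
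Lemma~\ref{correct} gives $z=\Pi_u(g_1,\dots,g_m)$. Choose words $\gamma_j$ of length at most $D(2w)$ with $d(\gamma_j,g_j)\leq e^{-2w}$. By \eqref{lip},
$$d\big(g,\Pi_u(\gamma_1,\dots,\gamma_m)\gamma\big)\ll s^{2C+1}e^{-s-2w}\leq t^{-1}e^{-s-w}.$$
For large $t$, this distance is at most $e^{-s-w}$. The word $\Pi_u(\gamma_1,\dots,\gamma_m)$ uses each $\gamma_j$ twice and $u$ exactly $2m$ times, which proves \eqref{step}.

Sum \eqref{step} over $s=w,2w,\dots,(M-1)w$ and use $D(w)\leq D(2w)$. This gives
$$D(t)\leq 2mM\,D(2t/M)+O(Mte^{C\lambda}).$$
In terms of $E(t)=D(t)/t$, there are thus constants $A$ and $t_0$ such that
$$E(t)\leq4m\,E(2t/M)+Ae^{(C+1)\lambda}\qquad(t\geq t_0).$$
Enlarging $t_0$, we may assume that for $t\geq t_0$ we have $1\leq 2t/M\leq t/2$ and
$$\log(2t/M)\leq\lambda^2-\lambda+\log2\leq(\lambda-\tfrac13)^2.$$
Choose $\beta\geq C+1$ with $4me^{-\beta/3}\leq\frac12$, and $B\geq 2A$ with $E\leq B$ on $[1,t_0]$. Induction on the dyadic range of $t$ now yields $E(t)\leq Be^{\beta\sqrt{\log t}}$ for all $t\geq1$.
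\end{proof}

The proof is constructive as soon as the small elements are.

\begin{proposition}\label{algorithm}
Suppose that words $u$ satisfying \eqref{short} can be computed in time polynomial in $s$. Then a word of length $te^{O(\sqrt{\log t})}$ within $e^{-t}$ of a given $g\in G$ can be computed in time polynomial in $t$.
\end{proposition}
\begin{proof}
Follow the preceding proof, with a finite table of words for $t\leq t_0$. A call at accuracy $e^{-t}$ makes at most $mM$ recursive calls at accuracy $e^{-2t/M}$. The total number $T(t)$ of calls therefore satisfies $T(t)\leq1+mM\,T(2t/M)$, and the same induction gives $T(t)\leq te^{O(\sqrt{\log t})}$.

Apart from its recursive calls, each call performs fewer than $M$ corrections. A correction requires the word $u$, the values to $O(t)$ digits of words of length $O(t^2)$, and an approximate fixed point of \eqref{newton}, which is reached in $O(t)$ iterations. All this takes polynomial time. The fixed point is needed only up to $e^{-2w}$, since \eqref{lip} absorbs an error of that size. The targets of the recursive calls can thus be taken of the form $e^{A_j}$, where $A_j$ has rational coordinates with $O(t)$ digits.
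\end{proof}

\section{Subgroups normalized by a rotation}\label{sec:rotations}

From now on, $\Gamma$ is normalized by a rotation $a$ of even order $q>2$, with $\Ad a=\exp(\theta\ad H)$. By Theorem~\ref{criterion} and Proposition~\ref{algorithm}, Theorem~\ref{main} reduces to the following statement.

\begin{theorem}\label{allscales}
For all large $s$, one can compute in time polynomial in $s$ a word $u\in\Gamma$ with
$$\ell(u)\ll s\log s\qquad\text{and}\qquad\log|u|=-s+O(\log s).$$
\end{theorem}

\begin{remark}\label{normalize}
Let $N$ be a prime divisor of $q/2$. Some power of $\Ad a$ equals $\exp(\frac\pi N\ad H)$. Only conjugation by $a$ will be used, so we may assume that
$$a=\exp\big(\tfrac\pi NH\big).$$
Replacing $S$ by the finite set $\bigcup_ja^jSa^{-j}$ changes $\ell$ by a bounded factor. We may therefore also assume that conjugation by $a$ preserves $\ell$.
\end{remark}

The proof has two steps. We first construct a substitution that multiplies lengths by $N$ and raises a certain cosine exactly to the power $N$. The equality of these two factors is what produces the exponent $1$. By comparison, the commutator of two elements of equal length and size multiplies the length by $4$ and only squares the size. The substitution gives small elements at the scales $N^k$, and the second step fills in the remaining scales.

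\subsection{Exact powers}

The goal of this subsection is the following.

\begin{proposition}\label{ladder}
There are $\sigma>0$ and explicit words $u_k\in\Gamma$ such that, for all large $k$,
$$\ell(u_k)\ll N^k\qquad\text{and}\qquad|u_k|\simeq e^{-\sigma N^k}.$$
\end{proposition}

It rests on two identities in $SU(2)$. We view $SU(2)$ as the unit quaternions and its Lie algebra as the space $\R^3$ of pure quaternions, with $\bk=\diag(i,-i)$. For a unit vector $n$, the element $\exp(\theta n/2)$ acts on $\R^3$ as the rotation of angle $\theta$ about $n$, and $\exp(\pi n/2)=n$.

Call $x\in SU(2)$ \emph{equatorial} if $\bk x\bk^{-1}=x^{-1}$. Equivalently, both diagonal entries of $x$ equal $\re x$. For every unit vector $n$, the element
\begin{equation}\label{twoturns}
\bk\,n^{-1}=\langle\bk,n\rangle-\bk\times n
\end{equation}
is equatorial, with real part $\langle\bk,n\rangle$.

\begin{lemma}\label{square}
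Let $n$ be a unit vector and $n'$ the image of $\bk$ under the rotation of angle $\pi/2$ about $n$. Then $\langle\bk,n'\rangle=\langle\bk,n\rangle^2$.
\end{lemma}
\begin{proof}
We have $n'=\langle\bk,n\rangle n+n\times\bk$, and the last term is orthogonal to $\bk$.
\end{proof}

The second identity belongs to a family known from fixed-point quantum search \cite{Gr}, composite pulses \cite{TV} and the braiding of Fibonacci anyons \cite{Re}. We include a short proof.

\begin{lemma}\label{oddpower}
Let $N$ be odd, $b=\exp(\pi\bk/N)$ and $m_j=j(j+1)/2$. If $x$ is equatorial, then so is
$$x'=\prod_{j=0}^{N-1}b^{m_j}xb^{-m_j},$$
and $\re x'=(\re x)^N$.
\end{lemma}
\begin{proof}
Conjugation by $b$ is conjugation by $\Delta=\diag(1,\zeta)$, where $\zeta=e^{-2\pi i/N}$. Since $N$ is odd, the difference
$$m_{N-1-j}-m_j=N\big(\tfrac{N-1}2-j\big)$$
is a multiple of $N$. So the factors of $x'$ form a palindrome. Each of them is inverted under conjugation by $\bk$, and hence so is $x'$.

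We have $m_j-m_{j-1}=j$ and $\Delta^{m_{N-1}}=1$, so that $x'=\prod_{j=0}^{N-1}\Delta^jx$. Consider the polynomial
$$f(z)=\tr\prod_{j=0}^{N-1}\big(\diag(1,z\zeta^j)\,x\big),$$
which has degree at most $N$. Replacing $z$ by $\zeta z$ permutes the factors cyclically, so $f(\zeta z)=f(z)$. Only the constant term and the term in $z^N$ can therefore be nonzero. Their coefficients are $x_{11}^N$ and $\zeta^{m_{N-1}}x_{22}^N=x_{22}^N$. Thus $2\re x'=f(1)=2(\re x)^N$.
\end{proof}

To bring these identities into $G$, we use the classical polysphere theorem. For $SU(d)$ it amounts to the decomposition of a pair of orthogonal projections into blocks of size at most two.

\begin{lemma}\label{polysphere}
For every $g\in G$, there are a homomorphism $\iota:SU(2)^r\to G$ with finite kernel, an element $H_c\in\g$ centralized by its image, and unit vectors $n_1,\dots,n_r\in\R^3$ such that
$$H=H_c+\tfrac12d\iota(\bk,\dots,\bk),\qquad\Ad(g)H=H_c+\tfrac12d\iota(n_1,\dots,n_r).$$
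\end{lemma}
\begin{proof}
Let $K$ be the centralizer of $H$ and $\g=\mathfrak k\oplus\mathfrak p$ the orthogonal decomposition. Then $G/K$ is a Hermitian symmetric space. Fix a maximal abelian subalgebra $\mathfrak t$ containing $H$.

By a theorem of Harish-Chandra \cite[Chapter~VIII, \S7]{He}, there are strongly orthogonal roots $\alpha_1,\dots,\alpha_r$ with $\alpha_j(H)=i$ such that the sum of the associated commuting subalgebras $\mathfrak{su}(2)$ contains a maximal abelian subspace $\mathfrak a$ of $\mathfrak p$. These subalgebras define $\iota$. We normalize it so that $\frac12 d\iota$ sends the vector $\bk$ of the $j$-th factor to an element of $\mathfrak t$ on which $\alpha_j$ takes the value $i$. The element $H_c=H-\frac12d\iota(\bk,\dots,\bk)$ of $\mathfrak t$ is then killed by every $\alpha_j$, so it is centralized by the image of $\iota$.

Finally $G=K\exp(\mathfrak a)K$ \cite[Chapter~V, \S6]{He}. Hence $\Ad(g)H=\Ad(k\,\iota(x))H$ for some $k\in K$ and $x\in SU(2)^r$. Conjugating $\iota$ and $H_c$ by $k$ gives the lemma.
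\end{proof}

\begin{proof}[Proof of Proposition~\ref{ladder}]
The element $a^N=\exp(\pi H)$ is not central. By density, we can choose $g\in\Gamma$ close to the identity and not commuting with $a^N$. Then $v_0=[a^N,g]$ lies in $\Gamma$ and is small and nontrivial, so that $v_0^4\neq1$.

Apply Lemma~\ref{polysphere} to $g$ and put $c_j=\langle\bk,n_j\rangle$. The factors $\exp(\pm\pi H_c)$ cancel in
\begin{equation}\label{vzero}
v_0=\exp(\pi H)\exp(-\pi\Ad(g)H)=\iota(\bk n_1^{-1},\dots,\bk n_r^{-1}).
\end{equation}
We construct $v_k\in\Gamma$, with $\ell(v_k)\ll N^k$, of the form
\begin{equation}\label{vk}
v_k=\iota(x_{k,1},\dots,x_{k,r}),\qquad\re x_{k,j}=c_j^{N^k}.
\end{equation}
For $k=0$, this is \eqref{vzero} and \eqref{twoturns}.

\medskip\noindent\underline{First case:} $N=2$.\\
Define $g_0=g$, $g_{k+1}=[g_k,a]$ and $v_k=[a^2,g_k]$. These elements lie in $\Gamma$. By Remark~\ref{normalize}, $\ell(g_{k+1})\leq2\ell(g_k)$ and $\ell(v_k)\leq2\ell(g_k)$.

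Let $H_k=\Ad(g_k)H$. As $a$ centralizes $H$ and $g_kag_k^{-1}=\exp(\frac\pi2H_k)$, we have
$$H_{k+1}=\exp\big(\tfrac\pi2\ad H_k\big)H.$$
By induction, $H_k=H_c+\frac12d\iota(n_{k,1},\dots,n_{k,r})$, where $n_{0,j}=n_j$ and $n_{k+1,j}$ is the image of $\bk$ under the rotation of angle $\pi/2$ about $n_{k,j}$. Lemma~\ref{square} gives $\langle\bk,n_{k,j}\rangle=c_j^{2^k}$. The computation \eqref{vzero}, with $g_k$ in place of $g$, now yields \eqref{vk} with $x_{k,j}=\bk\,n_{k,j}^{-1}$.

\medskip\noindent\underline{Second case:} $N$ is odd.\\
Define
$$v_{k+1}=\prod_{j=0}^{N-1}a^{2m_j}v_ka^{-2m_j}.$$
Then $v_{k+1}\in\Gamma$ and $\ell(v_{k+1})\leq N\ell(v_k)$. On the image of $\iota$, conjugation by $a^2$ is conjugation by $\iota(b,\dots,b)$. The components in \eqref{vzero} are equatorial, so \eqref{vk} follows from Lemma~\ref{oddpower} by induction.

\medskip
In both cases, set $u_k=v_k^4$. A unit quaternion with real part $0$ or $\pm1$ has fourth power $1$. Since $v_0^4\neq1$, some $c_j$ satisfies $0<|c_j|<1$. Define $\sigma>0$ by
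$$e^{-\sigma}=\max\{|c_j| \,;\, |c_j|<1\}.$$
If $|c_j|=1$, then $x_{k,j}^4=1$ for all $k$. Otherwise, write $\re x_{k,j}=\cos\phi$, where
$$\phi=\tfrac\pi2-\arcsin\big(c_j^{N^k}\big).$$
For large $k$, the distance from $x_{k,j}^4$ to $1$ in the unit sphere of the quaternions is then $4\arcsin(|c_j|^{N^k})$. As $\iota$ has finite kernel, it is bi-Lipschitz near the identity. We conclude that $|u_k|\simeq e^{-\sigma N^k}$.
\end{proof}

\subsection{From the scales $N^k$ to all scales}

The remaining scales are obtained from the expansion of $s/\sigma$ in base $N$. The commutators are nested so that the shortest words are the ones repeated most often.

\begin{proof}[Proof of Theorem~\ref{allscales}]
Fix $k_0$ so large that, for $k\geq k_0$, Proposition~\ref{ladder} holds and $u_k$ lies in a small ball about the identity. We take this ball small enough that Lemma~\ref{multiply} applies in it and that it is stable under commutators. For $u,v\in\Gamma$ in the ball, write $u\star v$ for a commutator $[u,h_jvh_j^{-1}]$ given by that lemma. Then
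\begin{equation}\label{star}
\ell(u\star v)\leq2\ell(u)+2\ell(v)+O(1),\qquad\log|u\star v|=\log|u|+\log|v|+O(1).
\end{equation}

For large $s$, write
$$\frac s\sigma=\sum_{k=k_0}^Kd_kN^k+O(1),\qquad0\leq d_k<N,\quad d_K\neq0.$$
Thus $N^K\simeq s$ and $K\ll\log s$. When $d_k\neq0$, let $y_k$ be a $\star$-product of $d_k$ copies of $u_k$. The number of factors is bounded, so
$$\ell(y_k)\ll N^k,\qquad\log|y_k|=-\sigma d_kN^k+O(1).$$
Start from the least index $k$ with $d_k\neq0$, and put $z_k=y_k$ there. For each larger index, put $z_k=y_k\star z_{k-1}$ if $d_k\neq0$, and $z_k=z_{k-1}$ otherwise.

By \eqref{star}, $\ell(z_k)\leq2\ell(z_{k-1})+O(N^k)$. Since $N\geq2$, the word $u=z_K$ satisfies
$$\ell(u)\ll\sum_{k\leq K}2^{K-k}N^k\leq(K+1)N^K\ll s\log s$$
and
$$\log|u|=-\sigma\sum_kd_kN^k+O(K)=-s+O(\log s).$$

It remains to check that $u$ can be computed in polynomial time. The digits $d_k$ require $\sigma$ only up to $O(1/s)$. This is provided by $\sigma=-N^{-k}\log|u_k|+O(N^{-k})$, with $N^k\simeq s$. Each of the $O(\log s)$ products $\star$ is found by evaluating the $m$ candidate commutators to $O(s)$ digits and keeping one whose size is maximal up to a factor $2$.
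\end{proof}

This proves Theorem~\ref{main}. Corollary~\ref{gates} is the case $G=PU(2^n)$, $t=\log\frac1\delta$. Indeed, if $P$ is the projection onto the $i$-eigenspace of the phase gate and $H=i(P-\frac12)$, then $\ad H$ has eigenvalues $0,\pm i$, and the phase gate equals $\exp(\frac\pi2H)$ up to a scalar.

\begin{remark}
The words $u_k$ are highly repetitive, and the simple random walk produces them with exponentially small probability. The argument therefore does not give the almost Diophantine property of \cite{BS}, which concerns all but an exponentially small proportion of words.
\end{remark}

\end{document}
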